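\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,longtable,hyperref}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Ques}[Thm]{Question}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Not}[Thm]{Notation}
\def\C{\mathbb C}\def\P{\mathbb P}\def\Q{\mathbb Q}\def\Z{\mathbb Z}
\def\cO{\mathcal O}\def\cY{\mathcal Y}\def\fM{\mathfrak M}
\def\SL{\mathrm{SL}}\def\PGL{\mathrm{PGL}}\def\ch{\mathrm{ch}}
\def\age{\mathrm{age}}\def\ord{\mathrm{ord}}
\def\I{\mathsf I}\def\Cl{\mathsf C}\def\Mb{\overline M_{0,e}}\def\Hb{\overline H{}'}

\title{Rational curves on the Mukai--Umemura threefold and icosahedral Hurwitz spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
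We determine the maximal rationally connected fibration of the spaces of rational curves of large degree on the Mukai--Umemura threefold. Its fibers are the orbits of the automorphism group, and its base is a Hurwitz space of icosahedral covers, which we prove to be of general type. It follows that this rational Fano threefold, whose intermediate Jacobian is trivial, is not rationally simply connected. We also show that the rational curves of large degree through a general point are parametrized by varieties of general type.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fano varieties are rationally connected, but the spaces of rational curves on them need not be. De Jong and Starr singled out the \emph{rationally simply connected} varieties, for which the rational curves of large degree through two general points form a rationally connected family \cite{dJS06}. This property underlies the existence of rational points over function fields of surfaces in \cite{dJHS}. It holds for hypersurfaces of low degree, while obstructions for other hypersurfaces were found in \cite{Sta,dJS04,Beh}.

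For a Fano threefold there is an evident obstruction, the Abel--Jacobi map to the intermediate Jacobian. A question going back to de Jong asks whether, in large degree, this map is the maximal rationally connected (MRC) fibration of the space of rational curves. See \cite{HRS} for curves of low degree on cubic threefolds, and \cite{Cas} for a positive answer on intersections of two quadrics.

In this paper we settle both problems for the Mukai--Umemura threefold. We work over $\C$.

\subsection{Rational simple connectedness of Fano threefolds}

Four families of Fano threefolds of Picard rank one have trivial intermediate Jacobian: $\P^3$, the quadric, the quintic del Pezzo threefold $V_5$, and the threefolds $V_{22}$. All of them are rational, and each family contains a compactification of a quotient of $\SL_2$ by a finite group. The spaces of rational curves on the first two are rational \cite{KP}, and Fanelli, Gruson and Perrin proved that $V_5$ is rationally simply connected \cite{FGP}. The remaining compactification is the Mukai--Umemura threefold $X$, a $V_{22}$ with automorphism group $\PGL_2$ and open orbit $\PGL_2/\mathfrak A_5$ \cite{MU}.

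Let $R_e(X)$ be the moduli space of free maps $f\colon\P^1\to X$ of anticanonical degree $e$ whose image is not a conic. It has pure dimension $e$ and contains all very free maps of degree $e$.

\begin{Thm}[Theorem \ref{thm:mrc}]\label{thm:intro1}
Let $e\geq 10^4$. Then $R_e(X)$ is non-empty. For every irreducible component $M$ of $R_e(X)$, the MRC fibration of $M$ is the rational quotient by $\PGL_2$, and its base is a variety of general type of dimension $e-3$.
\end{Thm}

\begin{Cor}[Corollary \ref{cor:rsc}]\label{cor:intro}
The Mukai--Umemura threefold is not rationally simply connected. For $e\ge10^4$, the Abel--Jacobi map is not the MRC fibration of any component of $R_e(X)$.
\end{Cor}

Thus a rational Fano threefold of Picard rank one with a dense orbit can fail to be rationally simply connected. Moreover, the only rational curves through a very general point of $M$ are those contained in its orbit.

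\subsection{Icosahedral Hurwitz spaces}

Let $\I\subset\SL_2(\C)$ be the binary icosahedral group. Let $\Cl\subset\I$ be the conjugacy class of the twelve elements with eigenvalues $\exp(\pm 2\pi\sqrt{-1}/10)$. We write $H_e$ for the moduli space of connected $\I$-covers of $\P^1$ with $e$ unordered branch points and all local monodromies in $\Cl$, up to automorphisms of $\P^1$. A general curve in $R_e(X)$ meets the boundary of the open orbit in $e$ points and determines such a cover. This link between curves on $\SL_2$-threefolds and connections with finite monodromy is due to Hitchin, who used it to solve Painlev\'e equations \cite{Hit95,Hit03}. Theorem \ref{thm:intro1} comes down to the following statement.

\begin{Thm}[Theorem \ref{thm:hurwitz}]\label{thm:intro2}
For $e\geq10^4$, every irreducible component of $H_e$ is of general type.
\end{Thm}

It matters that the branch points are unordered. The space $H_e$ is a finite cover of the unirational variety $M_{0,e}/\mathfrak S_e$. The cover is unramified along the divisor where two branch points with equal monodromy collide, so the ramification formula alone does not make the canonical class effective.

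\subsection{Jumping divisors and valuations}

As in the work of Harris and Mumford \cite{HM}, and of Farkas and Mullane on Hurwitz spaces \cite{FM}, the proof has two parts: we construct effective divisors, and then we control the singularities of a compactification.

A representation of $\I$, together with exponents $w_1,\dots,w_e$ at the branch points, defines a vector bundle on $\P^1$. If this bundle is trivial for the general cover, then the covers for which it jumps form a divisor. This is Malgrange's divisor, the zero locus of the isomonodromic tau function \cite{Mal,JMU}, and it is an analogue of the Maroni divisors of \cite{DP,vdGK}. We extend it to an effective divisor of class
\[
\sum_k\tfrac12|w_k|^2\psi_k-\sum_D\tfrac12|u_D|^2\delta_D,
\]
where $D$ runs over the boundary divisors and $u_D$ is a vector of exponents for the monodromy around the node. To do so we twist by components of the singular fibers, as in \cite{vdGK}.

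We use three representations, of dimensions $2$, $2$ and $3$. With weights $12$, $\frac52$ and $\frac{10}3$, their divisors compensate for the poles of the log canonical class along all boundary divisors at once. For the exceptional divisors of a resolution we combine a Reid--Tai computation with the action of braids on the monodromy. The few valuations that escape both arguments are centered where a jumping divisor has very large multiplicity.

\subsection{Applications}

Fixing a point of the open orbit leaves only finitely many automorphisms, and the uniruledness disappears with the rest.

\begin{Thm}[Theorem \ref{thm:pointed}]\label{thm:intro3}
Let $e\ge10^4$, let $M$ be a component of $R_e(X)$, and let $x$ be a point of the open orbit. Then the space of pointed curves $(f,p)$ with $f\in M$ and $f(p)=x$ is irreducible and of general type.
\end{Thm}

\subsection*{Further directions}
We have not tried to optimize the bound $10^4$. Our argument needs the dense orbit, and we make no claim about the other threefolds $V_{22}$. See Section \ref{sec:questions}.

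\subsection*{Organization of the paper}
Section \ref{sec:mu} relates $R_e(X)$ to $H_e$. In Section \ref{sec:jump} we compute the class of a jumping divisor for an arbitrary finite group. Section \ref{sec:dec} applies this to the icosahedral group and decomposes the log canonical class. In Section \ref{sec:kod} we estimate discrepancies and prove Theorem \ref{thm:intro2}. The remaining statements are deduced in Section \ref{sec:app}. Appendix \ref{app} contains the numerical values.

\medskip
\noindent\textbf{Notation}
\begin{longtable}{cp{0.8\textwidth}}
$X$, $U$, $B$ & the Mukai--Umemura threefold, its open orbit, its boundary divisor\\
$\I$, $\Cl$ & the binary icosahedral group and its distinguished class\\
$H$, $H'$, $\Hb$ & a component of $H_e$, its ordered version, and a compactification of the latter\\
$\psi_k$, $\delta_S$ & cotangent and boundary classes on $\Mb$, and their pullbacks\\
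$\psi$, $\delta$ & the sums of these classes\\
$h(w)$ & $\frac12\sum_l w_l^2$, for $w\in\Q^r$\\
$\{a\}$ & the fractional part of $a\in\Q$
\end{longtable}

\section{Rational curves and icosahedral covers}\label{sec:mu}

In this section we attach an $\I$-cover to a general curve on $X$, and show that it determines the curve up to $\PGL_2$.

\subsection{Review: The Mukai--Umemura threefold}

Let $\Phi=xy(x^{10}+11x^5y^5-y^{10})$, and let $X\subset\P^{12}$ be the closure of the $\SL_2$-orbit of $[\Phi]$. The stabilizer of $[\Phi]$ is $\I$.

\begin{Thm}[\cite{MU}]
The variety $X$ is a smooth Fano threefold of Picard rank one with $-K_X=\cO_X(1)$. It consists of three orbits: $U=\SL_2/\I$, the two-dimensional orbit $B^\circ$ of $[x^{11}y]$, and the one-dimensional orbit of $[x^{12}]$.
\end{Thm}

Put $B=X\setminus U$. Let $d(s)\in\SL_2$ be the diagonal element acting by $(x,y)\mapsto(s^{-1}x,sy)$, and let $g_0=d(\exp(2\pi\sqrt{-1}/10))\in\Cl$. The closure of the orbit of $[\Phi]$ under the diagonal torus is the conic
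\[
\gamma(u)=[x^{11}y+11u\,x^6y^6-u^2xy^{11}],\qquad u=s^{10}.
\]

\begin{Lem}\label{lem:local}
The divisor $B$ is anticanonical. A holomorphic map $f$ from a small punctured disc to $U$ extends over the origin, meeting $B^\circ$ transversally there, if and only if its lifts to $\SL_2$ have the form
\begin{equation}\label{eq:local}
\tilde f(z)=a(z)\,d(z^{1/10})\,k,
\end{equation}
with $a$ holomorphic at the origin and $k\in\I$. The monodromy of such a lift is $k^{-1}g_0k\in\Cl$.
\end{Lem}

\begin{proof}
The tangent space of $B^\circ$ at $\gamma(0)$ is spanned by $x^{12}$ and $x^{10}y^2$, so $\gamma$ is transversal to $B^\circ$. Hence $(n_+,n_-,u)\mapsto n_+n_-\gamma(u)$, with $n_\pm$ in the two unipotent triangular subgroups, is a local chart of $X$ in which $B=\{u=0\}$. Along $\gamma$, the Lie algebra gives the vector fields $\partial_{n_+}$, $\partial_{n_-}$ and $10u\partial_u$. Their wedge product vanishes simply along $B$ and nowhere on $U$, which proves the first claim.

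If $f$ is transversal to $B^\circ$, we translate it into this chart. Then $u(f(z))$ is $z$ times a unit, and we get \eqref{eq:local}. Conversely, \eqref{eq:local} gives $f(z)=a(z)\gamma(z)$, which is transversal to the orbit $B^\circ$.
\end{proof}

\subsection{The monodromy map}

Let $M$ be a component of $R_e(X)$. A general $f\in M$ avoids the closed orbit by \cite[II.3.7]{Kol}. It is transversal to $B^\circ$, because the evaluation map is smooth along free curves. These conditions define a dense $\PGL_2$-invariant open set $M^\circ\subset M$. For $f\in M^\circ$, the pullback of $\SL_2\to U$ is an $\I$-cover of $\P^1$ branched at the $e$ points of $f^{-1}(B)$.

\begin{Prop}\label{prop:monodromy}
Let $e\ge5$. This construction defines a dominant map $\mu\colon M^\circ\to H$ to a component $H$ of $H_e$. Each non-empty fiber of $\mu$ is a single $\PGL_2$-orbit.
\end{Prop}

\begin{proof}
Two non-commuting elements of $\Cl$ generate $\I$. So if the cover is disconnected, we may choose a lift $\tilde f$ with monodromy in $\langle g_0\rangle$. At each branch point, the element $k$ of \eqref{eq:local} then normalizes the diagonal torus $\mathbb T$. Therefore $\tilde f\,\mathbb T$ extends to a holomorphic map from $\P^1$ to the affine variety $\SL_2/\mathbb T$, and is constant. The image of $f$ is then a translate of the conic $\gamma$, which is excluded. Thus $\mu$ takes values in $H_e$.

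The map $\mu$ is constant on orbits. Suppose that $f$ and $f'$ define the same cover, and choose lifts with the same monodromy. The map $\tilde f'\tilde f^{-1}$ is single valued. At a branch point we have $k^{-1}g_0k=k'^{-1}g_0k'$, so $k'k^{-1}$ is diagonal and $\tilde f'\tilde f^{-1}=a'k'k^{-1}a^{-1}$ is holomorphic. Hence $\tilde f'\tilde f^{-1}$ is constant, and $f'$ is a translate of $f$. The fibers thus have dimension at most $3$. Since $\dim H_e=e-3$, the map $\mu$ dominates a component.
\end{proof}

\section{Jumping divisors on spaces of twisted covers}\label{sec:jump}

Throughout this section $\Gamma$ is a finite group and $\rho\colon\Gamma\to\SL_r(\C)$ is a representation.

\subsection{Review: Twisted covers and Riemann--Roch}

Let $\fM$ be a connected component of the stack of twisted $\Gamma$-covers of stable $e$-pointed curves of genus zero. By \cite{ACV}, it is a smooth proper Deligne--Mumford stack, whose coarse space is finite over $\Mb$. Let $\pi\colon\cY\to\fM$ be the universal twisted curve, with the stack structure kept at the nodes and forgotten at the markings $\sigma_1,\dots,\sigma_e$. Near a node with monodromy of order $n$, it has the form $[\{xy=t\}/\mu_n]$. Here $t$ is a local coordinate on $\fM$, and $t^n$ is the smoothing parameter on $\Mb$.

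\begin{Not}[Boundary divisors]\label{not:boundary}
A prime boundary divisor $D\subset\fM$ lies over a divisor $\delta_S$ of $\Mb$. We take $S=S(D)\subset\{1,\dots,e\}$ with $|S|\le e/2$. Let $g_D$ be the monodromy around the points of $S$, defined up to conjugacy, and let $n_D$ be its order. Put $\delta_D=n_DD$, so that $\delta_S$ is the sum of the $\delta_D$ over it. Let $Y_D$ be the component of $\pi^{-1}(D)$ carrying $S$. The line bundle $\cO(Y_D)$ has degree $-1/n_D$ on the general fiber of $Y_D\to D$. When we speak of a degree on $Y_D$, we mean on this fiber.
\end{Not}

The degree of a line bundle on $Y_D$, taken modulo $\Z$, is equivalent to its character at the node. So a vector bundle $F$ of rank $r$ on $\cY$ has characters $\alpha_{D,1},\dots,\alpha_{D,r}\in[0,1)$ along $D$. We use the Grothendieck--Riemann--Roch formula for twisted curves \cite{Toe,Chi,Tse} in the following form, where $\omega=c_1(\omega_\pi)$:
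\begin{equation}\label{eq:grr}
c_1(R\pi_*F)=\pi_*\Big(\ch_2(F)-\frac{c_1(F)\,\omega}2+\frac{r\omega^2}{12}\Big)
+\frac12\sum_D\sum_{l=1}^r\Big(\big(\alpha_{D,l}-\tfrac12\big)^2-\tfrac1{12}\Big)\delta_D.
\end{equation}
In genus zero we have $\pi_*\omega^2=-\delta$.

\subsection{The class of a jumping divisor}

A \emph{vector of exponents} for $g\in\Gamma$ is a vector $w\in\Q^r$ with $\sum_lw_l=0$ such that the eigenvalues of $\rho(g)$ are the numbers $\exp(2\pi\sqrt{-1}\,w_l)$. We call it \emph{reduced} if $\max w_l-\min w_l\le1$. A shortest vector of exponents is reduced.

Assume that the monodromy at each marking has $r$ distinct eigenvalues, and choose vectors of exponents $w_1,\dots,w_e$ at the markings. The representation $\rho$ defines a flat bundle on the complement of the markings in $\cY$. We extend it to a bundle $E$ on $\cY$, with a logarithmic connection, by using near $\sigma_k=\{z=0\}$ the frame
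\[
z^{-w_{k,1}}v_1,\ \dots,\ z^{-w_{k,r}}v_r,
\]
where the $v_l$ are multivalued flat eigenvectors of the monodromy. On a component of a fiber, a flat line subbundle of $E$ has degree equal to the sum of its exponents at the markings of that component.

For each $D$ choose a reduced vector of exponents $u_D$ for $g_D$, and let $m_D\ge0$ be its largest entry. There are integers $k_D$ such that $L=\cO(-\sigma_1+\sum k_DY_D)$ has degree $-m_D$ on $Y_D$ for every $D$. Put $F=E\otimes L$.

\begin{Def}[Jumping divisor]
Suppose that $E$ is trivial on the general fiber of $\pi$. Then $R\pi_*F$ vanishes generically, and is locally represented by a square matrix. The determinants of these matrices define an effective divisor $T$ on $\fM$ of class $-c_1(R\pi_*F)$.
\end{Def}

The corank of the matrix at a point $p$ is $h^0(\cY_p,F)$. Therefore
\begin{equation}\label{eq:mult}
\operatorname{mult}_pT\ \ge\ h^0(\cY_p,F).
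\end{equation}

\begin{Prop}\label{prop:class}
We have $T\sim_\Q\sum_kh(w_k)\psi_k-\sum_Dh(u_D)\delta_D$.
\end{Prop}

\begin{proof}
Restore for a moment the stack structure at the markings. The flat bundle then extends everywhere, and has no rational Chern classes. The bundle $E$ is obtained from it by twisting the flat eigenlines along $\sigma_k$ by $w_{k,l}\sigma_k$. Hence $c_1(E)=0$ and $\ch_2(E)=\sum_kh(w_k)\sigma_k^2$, which gives $\pi_*\ch_2(E)=-\sum_k h(w_k)\psi_k$.

The class $\Lambda=c_1(L)-\omega/2$ has degree zero on the general fiber, and degree $\nu_D=\frac12-m_D$ on $Y_D$. Up to a pullback it equals $-\sum n_D\nu_DY_D$, so $\pi_*\Lambda^2=-\sum\nu_D^2\delta_D$. The first term of \eqref{eq:grr} is thus
\[
\pi_*\Big(\ch_2(E)+\frac r2\Lambda^2-\frac r{24}\omega^2\Big)
=-\sum_kh(w_k)\psi_k+\sum_D\Big(\frac r{24}-\frac r2\nu_D^2\Big)\delta_D.
\]
The characters of $F$ are $\alpha_{D,l}=\{u_{D,l}-m_D\}$. As $u_{D,l}-m_D\in[-1,0]$, we have $(\alpha_{D,l}-\frac12)^2=(u_{D,l}+\nu_D)^2$. Since $\sum_l u_{D,l}=0$, the second term of \eqref{eq:grr} is
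\[
\sum_D\Big(h(u_D)+\frac r2\nu_D^2-\frac r{24}\Big)\delta_D.
\]
Adding the two terms proves the formula.
\end{proof}

\subsection{The generic splitting type}

The next lemma is a Grauert--M\"ulich argument. Arguments of this kind are familiar for isomonodromic families, see \cite{BHH,LL}.

\begin{Lem}\label{lem:gap}
Suppose that the local system defined by $\rho$ on a smooth fiber is irreducible. Write $E\cong\bigoplus\cO(a_l)$ on the general fiber, with $a_1\ge\dots\ge a_r$. Then $a_l-a_{l+1}\le1$ for all $l$.
\end{Lem}

\begin{proof}
Let the branch points $p_1,\dots,p_e\in\C$ vary in a small ball over which the splitting type is constant. Suppose that $a_l-a_{l+1}\ge2$. The first $l$ summands form a subbundle $A\subset E$ over the product of $\P^1$ with the ball. The connection induces a linear map
\[
A\to(E/A)\otimes\Omega^1(\log\textstyle\sum\sigma_k).
\]
Its contraction with $\partial/\partial p_k$ restricts on each fiber to a map $A\to(E/A)(p_k)$, which vanishes for degree reasons. The polar part along $\sigma_k$ is a multiple of $d(z-p_k)/(z-p_k)$, so the residue along $\sigma_k$ is zero. On each fiber we therefore get a map $A\to(E/A)\otimes\omega_{\P^1}$, and this vanishes too. So $A$ is preserved by the connection, contradicting irreducibility.
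\end{proof}

\begin{Cor}\label{cor:trivial}
Under the hypothesis of Lemma \ref{lem:gap}, fix a marking $i$.
\begin{enumerate}
\item If $r=2$, then $E$ is trivial on the general fiber.
\item If $r=3$, then either $E$ is trivial on the general fiber, or it becomes so after one entry of $w_i$ is lowered by $1$ and one is raised by $1$.
\end{enumerate}
\end{Cor}

\begin{proof}
As $\deg E=0$, the only non-trivial splitting allowed by Lemma \ref{lem:gap} is $\cO(1)\oplus\cO\oplus\cO(-1)$. Lowering an exponent replaces $E$ by the kernel of the projection to the corresponding eigenline of $E_{p_i}$. One of these projections is nonzero on $\cO(1)$, and its kernel is $\cO^2\oplus\cO(-1)$. At $p_i$, one of the eigenlines of the new bundle is not contained in $\cO^2$. Raising its exponent gives $\cO^3$. Triviality is an open condition, so it is enough to make these choices on one general fiber.
\end{proof}

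\section{A decomposition of the log canonical class}\label{sec:dec}

From now on $e\ge10^4$, and $H$ is a component of $H_e$. Let $H'$ be a component of the cover of $H$ obtained by ordering the branch points. It is finite and \'etale over $M_{0,e}$, and $H=H'/\Sigma$ for a subgroup $\Sigma\subset\mathfrak S_e$. Let $\Hb$ be the normalization of $\Mb$ in $H'$. It is the coarse space of a stack of twisted covers, so it is $\Q$-factorial. We use Notation \ref{not:boundary} on $\Hb$, with $g_D\in\I$. Here $\delta_D$ is the part of the pullback of $\delta_{S(D)}$ supported on $D$.

\subsection{Three local systems}

Let $\rho_1$ be the standard representation of $\I$. Let $\rho_2$ be its conjugate under $\sqrt5\mapsto-\sqrt5$, and put $\rho_3=\operatorname{Sym}^2\rho_2$. All three are irreducible. We extend them to representations of $\Gamma=\I\times\mu_6$ with trivial determinant, by letting $c\in\mu_6$ act as $1$, $c^3$ and $c^{-2}$ respectively. Let $\xi=\exp(2\pi\sqrt{-1}/6)$. For $g\in\Cl$, the element $(g,\xi)$ has the following reduced exponents, to which we attach weights $\lambda_a$.
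\begin{equation}\label{eq:data}
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|ccc}
a&1&2&3\\\hline
w^{(a)}&(\frac1{10},-\frac1{10})&(\frac15,-\frac15)&(-\frac13,\frac1{15},\frac4{15})\\
h(w^{(a)})&\frac1{100}&\frac1{25}&\frac7{75}\\
\lambda_a&12&\frac52&\frac{10}3
\end{array}
\qquad\quad\kappa:=\sum_a\lambda_ah(w^{(a)})=\frac{239}{450}.
\end{equation}

Fix a marking $i$. To each cover in $H'$ we add the $\mu_6$-cover with monodromy $\xi$ at $p_k$ for $k\neq i$, and $\xi^{1-e}$ at $p_i$. This determines a component $\fM_i$ of the stack of twisted $\Gamma$-covers, whose coarse space is again $\Hb$.

For the $a$-th representation we take the exponents $w^{(a)}$ at all $p_k$ with $k\ne i$. At $p_i$ we start from a reduced vector. Its value of $h$ is at most $\frac1{100}$, $\frac9{100}$ and $\frac4{25}$ for $a=1,2,3$ respectively. For $a=3$ we modify it as in Corollary \ref{cor:trivial}, after which
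\[
h\le\tfrac12\big(\sqrt{8/25}+\sqrt2\big)^2<2.
\]
We obtain jumping divisors $T_{a,i}$, which we regard as effective $\Q$-divisors on $\Hb$. In Proposition \ref{prop:class}, the coefficient of $\psi_k$ in $\sum_a\lambda_aT_{a,i}$ is $\kappa$ if $k\ne i$, and is at most $\kappa+7$ if $k=i$.

\begin{Not}[Angles and pairs]\label{not:pairs}
The \emph{angle} of an element of $\I$ is the number $\varphi\in[0,\frac12]$ for which its eigenvalues are $\exp(\pm2\pi\sqrt{-1}\,\varphi)$. For $g,g'\in\Cl$, the product $gg'$ has one of four angles (Appendix \ref{app}). The angle is $\frac15$ if $g'=g$, it is $0$ if $g'=g^{-1}$, and it is $\frac16$ or $\frac1{10}$ if $g$ and $g'$ do not commute. We call $D$ an \emph{equal pair} if $|S(D)|=2$ and $g_D$ has angle $\frac15$.
\end{Not}

\subsection{Extra vanishing at abelian monodromy}

When the monodromy on a component of a singular fiber is abelian, the bundle of rank three splits there, and its determinant of cohomology is forced to vanish. We need two instances of this.

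\begin{Lem}\label{lem:equal}
If $D$ is an equal pair and $i\notin S(D)$, then $T_{3,i}\ge\frac15\delta_D$.
\end{Lem}

\begin{proof}
Restrict to a disc with coordinate $t$, transversal to $D$ at a general point in a chart of $\fM_i$. Let $Y$ be the component of the central fiber carrying $S(D)$. Near $Y$ the monodromy is cyclic, so $E$ is a sum of three line bundles there. Their degrees on $Y$ are the entries of $2w^{(3)}=(-\frac23,\frac2{15},\frac8{15})$. On the other hand $u_D=(\frac13,\frac2{15},-\frac7{15})$, so $m_D=\frac13$. Thus near $Y$ the bundle $F$ has a summand $P$ of degree $\frac15$.

Put $m=n_D/5$. The line bundle $P(mY)$ is trivial on $Y$. It is trivial on every infinitesimal neighborhood of $Y$, because $H^1(Y,\cO(-lY))=0$ for $l>0$. Let $s$ be a trivializing section. Then $t^ms$ is a section of $P$ which is nonzero along $Y$, and which is divisible by $t^m$ away from $Y$. Extending it by zero gives a global section of $F/t^mF$ that is nonzero modulo $t$. So the matrix representing $R\pi_*F$ has an elementary divisor divisible by $t^m$, and $T_{3,i}\ge mD$.
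\end{proof}

Let $T^\circ_{3,i}$ be the effective divisor obtained by subtracting from $T_{3,i}$ all the divisors $\frac15\delta_D$ of Lemma \ref{lem:equal}.

\begin{Lem}\label{lem:abelian}
Let $p\in\fM_i$. Suppose that $\cY_p$ consists of a central component and at most three irreducible tails, each with at most three markings. If the monodromy on the central component is abelian, then $\operatorname{mult}_pT_{3,i}\ge e/7$.
\end{Lem}

\begin{proof}
On the central component, $E$ is a sum of three flat line bundles of total degree zero. On one of them the monodromy in $\I$ acts trivially. Its exponent is $-\frac13$ at every central marking other than $p_i$, and there are at least $e-10$ such markings. Its exponent at $p_i$, if this marking is central, is at most $2$. So its degree is at most $-(e-16)/3$, and another summand has degree at least $(e-16)/6$.

The line bundle $L$ has total degree $-1$ and non-positive degree on each tail, so its degree on the central component is at least $-1$. Sections on this component that vanish at the nodes extend by zero. Hence $h^0(\cY_p,F)\ge(e-16)/6-3\ge e/7$, and we conclude by \eqref{eq:mult}.
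\end{proof}

\subsection{The boundary coefficients}

\begin{Prop}\label{prop:dec}
On $\Hb$ we have
\[
K_{\Mb}+\delta\ \sim_\Q\ N+T+\sum_Dc_D\delta_D,
\qquad
T=\frac1e\sum_{i=1}^e\big(\lambda_1T_{1,i}+\lambda_2T_{2,i}+\lambda_3T^\circ_{3,i}\big),
\]
where $N$ is nef and big. The coefficients $c_D$ satisfy the following lower bounds, in terms of $j=|S(D)|$ and of the angle $\varphi$ of $g_D$:
\begin{equation}\label{eq:c}
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|cccc|cc|c|c|c|c|c}
j&2&2&2&2&3&3&4&5&6&\ge7&\ge60\\
\varphi&\frac15&0&\frac16&\frac1{10}&\frac3{10}&\text{any}&\text{any}&\text{any}&\text{any}&\text{any}&\text{any}\\\hline
c_D\ge&2&1&\frac23&\frac12&2&1&\frac32&\frac43&\frac95&2&24
\end{array}
\end{equation}
\end{Prop}

\begin{proof}
Let $u^{(a)}_D$ be a reduced vector of exponents for $(g_D,\xi^j)$ in the $a$-th representation. Put $b_D=\sum_a\lambda_ah(u^{(a)}_D)$, increased by $\lambda_3/5$ if $D$ is an equal pair. By Proposition \ref{prop:class}, the coefficient of $-\delta_D$ in the class of the $i$-th summand of $eT$ is $b_D$ if $i\notin S(D)$, and is non-negative otherwise. So
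\[
T\sim_\Q\sum_k\kappa_k\psi_k-\sum_Db'_D\delta_D,\qquad \kappa_k\le\kappa+\frac7e,\qquad b'_D\ge\Big(1-\frac je\Big)b_D.
\]
Put $N=\sum_k(\kappa+\frac8e-\kappa_k)\psi_k$. It is nef and big, since each $\psi_k$ is nef and $\psi$ is big. On $\Mb$ we have the standard relations
\[
K_{\Mb}+\delta=\psi-\delta,\qquad \psi=\sum_S\frac{|S|(e-|S|)}{e-1}\,\delta_S,
\]
where each boundary divisor is counted once. They give the required equivalence, with
\[
c_D=\Big(\frac{211}{450}-\frac8e\Big)\frac{j(e-j)}{e-1}-1+b'_D.
\]
For $j\le8$ the first term is at least $j(\frac{211}{450}-\frac{12}e)$, and $b'_D\ge\min(b_D,3)-\frac{3j}e$. Since $\frac{15}e\le\frac1{450}$, we get
\begin{equation}\label{eq:cbound}
c_D\ge\tfrac7{15}j-1+\min(b_D,3)\qquad(j\le8).
\end{equation}
This proves \eqref{eq:c} for $5\le j\le 8$. For $j\le4$ we insert the values of $b_D$ from Lemma \ref{lem:b}. Finally, the first term of $c_D$ increases with $j\le e/2$. It exceeds $3$ for $j=7$ and $25$ for $j=60$.
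\end{proof}

\section{The Kodaira dimension of the Hurwitz space}\label{sec:kod}

In this section we show that the effective divisor of Proposition \ref{prop:dec} absorbs all the discrepancies of a resolution of $\Hb/\Sigma$.

\subsection{Valuations and ages}

Let $W\to\Hb/\Sigma$ be a projective resolution, and let $q\colon W'\to W$ be the normalization of $W$ in the function field of $H'$. There is a $\Sigma$-equivariant birational morphism $f\colon W'\to\Hb$.

Fix a prime divisor $Z'\subset W'$, with image $Z$ and ramification index $m$, and put $v=\frac1m\ord_{Z'}$. Let $\tau\in\Sigma$ be the generator of the inertia group which multiplies a suitable local equation of $Z'$ by $\exp(2\pi\sqrt{-1}/m)$. If a function $y$ is multiplied by $\exp(2\pi\sqrt{-1}\,\theta)$, we say that it has \emph{weight} $\theta\in\Q/\Z$; then $v(y)\equiv\theta$ modulo $\Z$. The \emph{age} of $\tau$ on a vector space is the sum of the fractional parts of its weights.

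Let $\Omega$ be a local generator of $K_{\Mb}+\delta$, and define
\[
A(v)=\tfrac1m\big(\ord_{Z'}(f^*\Omega)+1\big).
\]
Near the generic point of $Z'$ we have $K_{W'}+Z'=q^*(K_W+Z)$. Letting $Z'$ vary, we obtain
\begin{equation}\label{eq:KW}
q^*K_W\sim f^*(K_{\Mb}+\delta)+\sum_{Z'}m\,(A(v)-1)\,Z'.
\end{equation}

A general point of $Z'$ maps to a stable curve $C\in\Mb$, and the permutation $\tau$ is induced by an automorphism of $C$. Each node $S$ of $C$ determines a boundary divisor $D$ of $\Hb$ through the center of $v$. We write $c_S=c_D$ and $v_S=v(\delta_S)=v(\delta_D)>0$.

The cotangent space of the boundary stratum through $C$ is
\[
\bigoplus_{Y\subset C}H^0\big(Y,\omega_Y^{\otimes2}(P_Y)\big),
\]
where $Y$ runs over the components of $C$, and $P_Y$ is the set of nodes and markings on $Y$. Write $\age(\tau)$ for the age of $\tau$ on this space. Choose smoothing parameters $t_S$ of the nodes, and complete them to local coordinates by eigenfunctions $y_l$ of $\tau$. Then
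\[
\Omega=\prod_l y_l\cdot\bigwedge_S d\log t_S\wedge\bigwedge_l d\log y_l.
\]
The pullback of a logarithmic form has at most a simple pole along $Z'$. This gives the Reid--Tai inequality
\begin{equation}\label{eq:age}
A(v)\ge\sum_lv(y_l)\ge\age(\tau).
\end{equation}

\begin{Lem}\label{lem:rotation}
Let $Y$ be a component of $C$, and let $s$ be the order of the rotation group induced on $Y$ by its stabilizer in $\langle\tau\rangle$.
\begin{enumerate}
\item If $s\ge5$, then $\age(\tau)\ge1$.
\item If $\tau(Y)=Y$, $|P_Y|\ge11$ and $s>1$, then $\age(\tau)\ge1$.
\item Suppose that a node $S$ has an orbit of length $k$. If the eigenvalue of $\tau^k$ on the conormal line spanned by $t_S$ has order dividing $n$, then $kv_S\in\frac1n\Z$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) For a suitable coordinate $z$, the set $P_Y$ contains the free orbit $\{z^s=1\}$. The differentials $dz^2/(z^s-1)$ and $z^{s-4}dz^2/(z^s-1)$ are independent eigenvectors of the rotation, with mutually inverse eigenvalues different from $1$. If $Y$ has an orbit of length $k$, then all $k$-th roots of these two numbers are eigenvalues of $\tau$. So $\tau$ has two opposite nonzero weights, whose fractional parts add up to $1$.

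(2) By (1) we may assume that $s\le4$. The space $H^0(Y,\omega_Y^{\otimes2}(P_Y))$ has a basis $z^l\eta$ with $0\le l\le|P_Y|-4$, where $\eta$ is an eigenvector. So each $s$-th root of unity occurs at least twice.

(3) The conormal line spanned by $t_S$ is the tensor product of the two cotangent lines at the node. Let $y$ be the product of the smoothing parameters over the orbit of $S$. Then $\tau$ multiplies $y$ by a unit, whose value at $C$ is the eigenvalue in question, and $v(y)=kv_S$.
\end{proof}

\subsection{The discrepancy estimate}

\begin{Prop}\label{prop:disc}
For every prime divisor $Z'\subset W'$ we have
\begin{equation}\label{eq:main}
A(v)+v(T)+\sum_Sc_Sv_S\ \ge\ 1.
\end{equation}
\end{Prop}

The first three steps of the proof use only the shape of $C$, and reduce to the case of a few small tails. The last step uses the monodromy.

\begin{proof}
All terms of \eqref{eq:main} are non-negative. Assume that their sum is less than $1$. By \eqref{eq:age} and Lemma \ref{lem:rotation}(1), every rotation induced on a component has order at most $4$.

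\smallskip\noindent\textbf{Step 1.} \emph{There is a central component, on which $\tau$ acts trivially.}

Let $S$ be a node with an orbit of length $k$. Then $\tau^{2k}$ preserves both adjacent components, and $\tau^{24k}$ acts trivially on them. By Lemma \ref{lem:rotation}(3), the orbit contributes at least $c_S/24$ to \eqref{eq:main}. It follows from \eqref{eq:c} that every node has fewer than $60$ markings on one of its sides.

Hence there is a unique component $Y_0$ such that each connected component of $\overline{C\setminus Y_0}$ carries fewer than $60$ markings. We call these connected components the \emph{tails}. The component $Y_0$ is preserved by $\tau$ and has more than $e/60$ special points. So $\tau$ acts trivially on it by Lemma \ref{lem:rotation}(2). There is at least one tail: otherwise $\tau=1$ and $\Omega$ is a regular form, which gives $A(v)\ge1$.

\smallskip\noindent\textbf{Step 2.} \emph{The contribution of a tail.}

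Consider a tail with $j$ markings, attached at the node $S$. Let $Y$ be its component meeting $Y_0$, and let $n+1=|P_Y|$. Since $\tau$ is trivial on $Y_0$, the cotangent line of $Y$ at the node has weight $v_S$. Therefore the order $s$ of $\tau$ on $Y$ is the denominator of $v_S$, and $s$ divides $n$ or $n-1$.

Choose a coordinate $z$ on $Y$ of weight $-v_S$, with a pole at the node. Let $Q(z)$ be the monic polynomial of degree $n$ vanishing at the other special points. The differentials $z^{n-2-l}dz^2/Q(z)$, for $1\le l\le n-2$, have weights $lv_S$. So the left side of \eqref{eq:main} is at least
\begin{equation}\label{eq:tail}
c_Sv_S+\sum_{l=1}^{n-2}\{lv_S\}.
\end{equation}
If $j=2$, then $v_S\in\frac12\Z$.

Now let $j\ge3$, so that $c_S\ge1$. Then $v_S<1$ and $s\in\{2,3,4\}$. The quantity \eqref{eq:tail} is at least $1$ in each of the following cases: $s=4$; $s=3$ and $n\ge4$; $v_S=\frac23$; $s=2$ and $n\ge3$. We are left with
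\[
n=s\in\{2,3\},\qquad v_S=\frac1n.
\]
In this case $\tau$ permutes cyclically the $n$ other special points of $Y$, so $n$ divides $j$. The quantity \eqref{eq:tail} equals $c_S/2$ if $n=2$, and $(c_S+1)/3$ if $n=3$. In particular $c_S<2$, and so $j\in\{3,4,6\}$.

\smallskip\noindent\textbf{Step 3.} \emph{The cases $j=4$ and $j=6$ do not occur.}

In these cases $Y$ carries an orbit of $n$ nodes $S'$, each cutting off $j/n$ markings. The automorphism $\tau^n$ is trivial on $Y$, and has order at most $j/n$ on the other component through $S'$. By Lemma \ref{lem:rotation}(3), this orbit contributes at least $c_{S'}\,n/j$. Using \eqref{eq:c}, the left side of \eqref{eq:main} is at least
\[
\tfrac34+\tfrac14,\qquad \tfrac9{10}+\tfrac13,\qquad \tfrac{14}{15}+\tfrac14
\]
for $(j,n)=(4,2)$, $(6,2)$ and $(6,3)$ respectively. Each of these is at least $1$.

So all tails are irreducible. Each of them is either a \emph{pair} with $v_S\in\frac12\Z$, or a \emph{triple} with $v_S=\frac13$. Each contributes at least $\frac14$, so there are at most three. None of them is an equal pair, since that would contribute at least $1$.

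\smallskip\noindent\textbf{Step 4.} \emph{The monodromy.}

A small loop around $Z$ in $W$ lies in $H$. It gives a mapping class $\beta$ of the $e$-punctured sphere which preserves the isomorphism class of the $\I$-cover. Along the loop the argument of $t_S$ increases by $2\pi v_S$, and $\tau$ is trivial on $Y_0$. Hence $\beta$ is supported on disjoint discs, one around the markings of each tail, and it rotates the markings in the disc of $S$ by the angle $2\pi v_S$.

Choose a base point outside the discs, and standard generators of the fundamental group adapted to them. The cover is given by a tuple $(g_1,\dots,g_e)\in\Cl^e$, on which $\beta$ acts as conjugation by some $\gamma\in\I$. As $\beta$ fixes all loops outside the discs, the element $\gamma$ centralizes the monodromy of the cover over $Y_0$.

Suppose first that $\gamma$ is central, so that $\beta$ fixes the tuple. On a pair, $\beta$ acts as the $2v_S$-th power of the half twist $(g,g')\mapsto(gg'g^{-1},g)$. The square of the half twist is conjugation by $gg'$. Let $\ell$ be the length of the orbit of $(g,g')$ under the half twist, so that $v_S\ge\ell/2$. If $g'=g^{-1}$, then $\ell=2$. If $g$ and $g'$ do not commute, then they generate $\I$, and $(gg')^\ell$ is central. Thus $\ell\ge3$ for the angle $\frac16$, and $\ell\ge5$ for the angle $\frac1{10}$. In all three cases \eqref{eq:c} gives $c_Sv_S\ge1$.

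On a triple with product $g_S$, the class $\beta$ acts by $(g,g',g'')\mapsto(g_Sg''g_S^{-1},g,g')$. So $g=g'=g''$ and $g_S$ has angle $\frac3{10}$. Then $c_S\ge2$, which was excluded in Step 2.

Hence $\gamma$ is not central. Its centralizer in $\I$ is abelian, so the monodromy over $Y_0$ is abelian. Fix $i$, and take a chart of $\fM_i$ at the center of $v$, with coordinates $\tilde t_S$ smoothing the nodes. Lemma \ref{lem:abelian} applies at every point of the smooth locus where all $\tilde t_S$ vanish. So the local equation of $T_{3,i}$ lies in the $\lceil e/7\rceil$-th power of the ideal generated by the $\tilde t_S$. Elements of $\Gamma$ have order at most $30$, so an extension of $v$ to this chart satisfies $v(\tilde t_S)\ge v_S/30\ge\frac1{90}$. Since $C$ has no equal pair, we find
\[
v(T^\circ_{3,i})=v(T_{3,i})\ge\frac e{630}>1
\]
for every $i$. Thus $v(T)>1$, which is the final contradiction.
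\end{proof}

\begin{Thm}\label{thm:hurwitz}
For $e\ge10^4$, every component $H$ of $H_e$ is of general type.
\end{Thm}

\begin{proof}
Combining \eqref{eq:KW} with Proposition \ref{prop:dec}, we get
\[
q^*K_W\sim_\Q f^*N+\sum_{Z'}m\Big(A(v)+v(T)+\sum_Sc_Sv_S-1\Big)Z'.
\]
The divisor $f^*N$ is big, and the sum is effective by Proposition \ref{prop:disc}. So $q^*K_W$ is big, and hence so is $K_W$.
\end{proof}

\section{Applications and further directions}\label{sec:app}

\subsection{The MRC fibration}

\begin{Thm}\label{thm:mrc}
Let $e\ge10^4$. Then $R_e(X)$ is non-empty, and its components are in bijection with those of $H_e$. For each component $M$, the map $\mu\colon M\dashrightarrow H$ is the rational quotient by $\PGL_2$ and is the MRC fibration of $M$. Its base is of general type and has dimension $e-3$.
\end{Thm}

\begin{proof}
By Proposition \ref{prop:monodromy}, the general fiber of $\mu$ is an orbit, so it is unirational. By Theorem \ref{thm:hurwitz}, the base is not uniruled. These two properties characterize the MRC fibration. The proof of Proposition \ref{prop:monodromy} also shows that distinct components of $R_e(X)$ dominate distinct components of $H_e$.

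Conversely, take a general cover in a component of $H_e$. By Corollary \ref{cor:trivial}, the bundle attached to $\rho_1$, with exponents $\pm\frac1{10}$ at all branch points, is trivial. In a trivialization, a multivalued flat frame becomes a map $\tilde f$ to $\SL_2$ with the given monodromy, which has the form \eqref{eq:local} at each branch point. By Lemma \ref{lem:local} it defines a map $f\colon\P^1\to X$ of degree $e$. This map is free, because global vector fields generate $T_X$ on $U$. Its image is not a conic: a conic not contained in $B$ meets $B$ in at most two points, and would give a cyclic monodromy group.

Finally, $H_e$ is non-empty. Indeed, by Notation \ref{not:pairs} there are non-commuting $g,g'\in\Cl$ with $gg'\in\Cl$. We can concatenate the tuples $(g,g^{-1})$, $(g',g'^{-1})$ and $(g,g',(gg')^{-1})$ to get a generating tuple of length $e$ with trivial product.
\end{proof}

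Several versions of rational simple connectedness are in use \cite{dJS06,dJHS,FGP}. For a Fano variety of Picard rank one, each of them requires at least the following. For all large $e$, there is a component of the space of very free rational curves of degree $e$ on which the evaluation map at two marked points has rationally connected general fiber.

\begin{Cor}\label{cor:rsc}
Let $e\ge10^4$, let $M$ be a component of $R_e(X)$, and let $M_2$ be the space of curves in $M$ with two marked points. If $M_2\to X\times X$ is dominant, then its general fiber is not rationally connected. In particular, $X$ is not rationally simply connected. Moreover, the Abel--Jacobi map is not the MRC fibration of $M$.
\end{Cor}

\begin{proof}
If the general fiber were rationally connected, then $M_2$ would be rationally connected by \cite{GHS}. So would $M$, contrary to Theorem \ref{thm:mrc}. The last claim holds because the intermediate Jacobian of $X$ is a point.
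\end{proof}

\subsection{Curves through a point}

\begin{Thm}\label{thm:pointed}
Let $e\ge10^4$, let $M$ be a component of $R_e(X)$, and let $x\in U$. The space $M_x$ of pointed curves $(f,p)$ with $f\in M$ and $f(p)=x$ is irreducible and of general type.
\end{Thm}

\begin{proof}
The space of pointed curves of $M$ is irreducible, and its evaluation map is $\PGL_2$-equivariant. So the translates of any component of $M_x$ are dense in it, and every component of $M_x$ dominates $H$.

Let $f\in M^\circ$ be general. Its branch set has no automorphisms. No non-trivial element of $\PGL_2$ fixes $f$ pointwise, since such an element would centralize the monodromy group $\mathfrak A_5$. Hence the fiber of $M_x\dashrightarrow H$ over $\mu(f)$ is
\[
\{(g,p)\in\PGL_2\times\P^1\mid g\cdot f(p)=x\}.
\]
This is the connected $\mathfrak A_5$-cover of $\P^1\setminus f^{-1}(B)$, whose compactification has genus $24e-59$. So $M_x$ is irreducible. It is fibered in curves of general type over a base of general type, so it is of general type by \cite{Vie}.
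\end{proof}

\subsection{Further questions}\label{sec:questions}

The constant $10^4$ comes from the crude estimate \eqref{eq:cbound}.

\begin{Ques}
What is the least $e$ for which a component of $R_e(X)$ is not rationally connected? Do intermediate Kodaira dimensions occur among the spaces $H_e$?
\end{Ques}

\begin{Ques}
Is any smooth $V_{22}$ rationally simply connected?
\end{Ques}

\appendix
\section{Exponents in the binary icosahedral group}\label{app}

As unit quaternions, the elements of $\Cl$ are $\cos\frac\pi5+\mathbf u\sin\frac\pi5$, where $\mathbf u$ is a vertex of the icosahedron. The product of two of them has real part
\[
\cos^2\tfrac\pi5-(\mathbf u\cdot\mathbf u')\sin^2\tfrac\pi5.
\]
For $\mathbf u\cdot\mathbf u'=1,\,-1,\,1/\sqrt5,\,-1/\sqrt5$ this gives the angles $\frac15,\,0,\,\frac16,\,\frac1{10}$ of Notation \ref{not:pairs}.

If $g\in\I$ has angle $\varphi$, then the eigenvalues of $\rho_2(g)$ are $\exp(\pm2\pi\sqrt{-1}\,\varphi')$, and those of $\rho_3(g)$ are $1$ and $\exp(\pm2\pi\sqrt{-1}\,\chi)$, where
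\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|ccccccccc}
\varphi&0&\frac1{10}&\frac16&\frac15&\frac14&\frac3{10}&\frac13&\frac25&\frac12\\\hline
\varphi'&0&\frac3{10}&\frac16&\frac25&\frac14&\frac1{10}&\frac13&\frac15&\frac12\\
\chi&0&\frac25&\frac13&\frac15&\frac12&\frac15&\frac13&\frac25&0
\end{array}
\]

\begin{Lem}\label{lem:b}
The numbers $b_D$ in the proof of Proposition \ref{prop:dec} take the following values.
\[
\renewcommand{\arraystretch}{1.45}
\begin{array}{c|ccccc}
\varphi&0&\frac1{10}&\frac16&\frac15&\ge\frac14\\\hline
j=2&\frac{10}9&\frac{1181}{1800}&\frac{167}{216}&\frac{478}{225}&\\
j=3&\frac58&\frac{113}{150}&\frac{53}{54}&\frac{383}{600}&\ge\frac34\\
j=4&\frac{10}9&\frac{1181}{1800}&\frac{167}{216}&\frac{328}{225}&\ge\frac34
\end{array}
\]
For $j=3$ and $\varphi=\frac3{10}$ we have $b_D=\frac{121}{75}$.
\end{Lem}

\begin{proof}
For $j=2$ and $j=4$, reduced exponents of $(g_D,\xi^j)$ in the three representations are
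\[
(\varphi,-\varphi),\qquad(\varphi',-\varphi'),\qquad\pm\big(-\tfrac13,\ \chi-\tfrac13,\ \tfrac23-\chi\big).
\]
Hence
\[
\sum_a\lambda_ah(u_D^{(a)})=12\varphi^2+\tfrac52\varphi'^2+\tfrac{10}3\big(\tfrac13-\chi(1-\chi)\big).
\]
For an equal pair we add $\lambda_3/5=\frac23$. For $j=3$, reduced exponents are $(\varphi,-\varphi)$, $(\frac12-\varphi',\varphi'-\frac12)$ and $(0,\chi,-\chi)$, so
\[
b_D=12\varphi^2+\tfrac52\big(\tfrac12-\varphi'\big)^2+\tfrac{10}3\chi^2.
\]
The last column follows from $b_D\ge12\varphi^2$, and the other values by substitution.
\end{proof}

\end{document}
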